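\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\e}{\varepsilon}

\newtheorem{lem}{Lemma}[section]
\newtheorem{theorem}[lem]{Theorem}
\newtheorem{obs}[lem]{Observation}
\theoremstyle{remark}
\newtheorem{remark}[lem]{Remark}
\newtheorem{defi}[lem]{Definition}
\newtheorem{example}[lem]{Example}

\begin{document}
\title{Random Subspace Arrangements and Expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We develop a geometric method for bounding spectral gaps and Kazhdan constants of random generating sets. The main result says that $O(\log\log D)$ random elements of any finite group have a uniform spectral gap in a given nontrivial irreducible representation of dimension $D$. Matrix concentration inequalities require about $\log D$ elements, and the new bound is sharp.

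As an application, $O(\log\log|G|)$ random elements of any nonabelian finite simple group $G$ define an expander, where the Alon--Roichman theorem needs $O(\log|G|)$. For classical groups in dimension $n$ it is enough to take $O(\log n)$ elements, over any finite field. For $\Sym(n)$ and $\Alt(n)$ we reduce the number from $O(n\log n)$ to $O((\log\log n)^2)$.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to estimate spectral gaps of generating sets which have no algebraic structure. In~\cite{Kas}, Kassabov bounds the spectral gap and the Kazhdan constant of a group in terms of angles between the fixed spaces of its subgroups. Such arguments need generators which lie in well understood subgroups, and random elements do not. We replace fixed spaces by spaces of almost invariant vectors, and study the angle between such a space and its translate by one more random generator.

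\begin{defi}
Let $g_1,\dots,g_k$ be elements of a finite group $G$. For a unitary representation $\pi$ put
\[
X_i^\pi=\tfrac12\left(\pi(g_i)+\pi(g_i)^{-1}\right),\qquad S_i^\pi=X_1^\pi+\dots+X_i^\pi .
\]
We denote by $\lambda$ the maximum of $\|S_k^\pi\|/k$ over the nontrivial irreducible $\pi$.
\end{defi}

The Laplacian of the Cayley graph has spectral gap at least $1-\lambda$, and the Kazhdan constant is at least $\sqrt{2-2\lambda}$. If $\lambda$ stays away from $1$, the Cayley graphs are expanders, and their diameters and mixing times are $O(\log|G|)$.

From now on the $g_i$ are independent and uniformly distributed. Alon and Roichman~\cite{AR} proved that $\lambda$ is small as soon as $k$ is a large multiple of $\log|G|$. This is optimal for abelian groups. For nonabelian simple groups, and above all for $\Alt(n)$, it is a well known problem whether a bounded $k$ is enough, see~\cite{KasSym,Lub}. Specially constructed bounded sets do give expanders~\cite{KasSym,KLN}. For random sets the answer is positive for $\SL_2(\F_p)$, by Bourgain and Gamburd~\cite{BG}, and for all simple groups of Lie type of bounded rank, by Breuillard, Green, Guralnick and Tao~\cite{BGGT}. For $\Alt(n)$, or for $\SL_n(\F_2)$, we know of no earlier proof that $o(\log|G|)$ random elements suffice.

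The obstacle is already present in a single irreducible representation of dimension $D$. The matrix Chernoff bound~\cite{AW,LR} requires $k$ to be of order $\log D$, and its sharp versions~\cite{BvH} require a power of $\log D$. Our main result replaces this by $\log\log D$.

\begin{theorem}
\label{th:main}
There is an absolute constant $C$ with the following property. Let $\RR$ be a set of nontrivial irreducible representations of a finite group, all of dimension at most $D$. Let $k\geq2$ and $0<\eta\leq1/2$. Then, with probability at least $1-\eta$,
\[
\|S_i^\pi\|\leq C\sqrt{k\,\log\frac{k\,|\RR|\,\log(3D)}{\eta}}
\qquad\mbox{for all $\pi\in\RR$ and $i\leq k$.}
\]
\end{theorem}

Thus a group with $h$ conjugacy classes becomes an expander with $O(\log h+\log\log|G|)$ random generators. Likewise, $O(\log\log N)$ random elements of any $2$-transitive group of degree $N$ define an expanding Schreier graph. The last bound is optimal for the affine group of $\F_p$, see Example~\ref{ex:affine}.

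Simple groups have too many representations for Theorem~\ref{th:main} to give the best result directly. Character estimates remove this difficulty. For permutations the geometric part of the proof can also be strengthened, which saves another logarithm.

\begin{theorem}
\label{th:sym}
There is an absolute constant $C$ such that the following holds for every fixed $\e>0$. If $G$ is $\Sym(n)$ or $\Alt(n)$ and $k\geq C\e^{-2}(\log\log n)^2$, then $\lambda\leq\e$ with probability tending to $1$ as $n\to\infty$.
\end{theorem}

\begin{theorem}
\label{th:lie}
For every $\e>0$ there is a constant $C(\e)$ with the following property. Let $G$ be a finite simple group of Lie type, and suppose that either
\begin{itemize}
\item[a)] $k\geq C(\e)\log\log|G|$, or
\item[b)] $G$ is classical, with natural module of dimension $n$, and $k\geq C(\e)\log n$.
\end{itemize}
Then $\lambda\leq\e$ with probability tending to $1$ as $|G|\to\infty$.
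\end{theorem}

In bounded rank, part b) gives expansion for a bounded number of random generators without any product theorem. We do not prove that a bounded number suffices in unbounded rank.

The closest earlier results in unbounded rank allow fewer generators but give weaker conclusions. Helfgott, Seress and Zuk~\cite{HSZ} obtained a spectral gap of size $n^{-O(1)}$ for two random permutations. Eberhard and Jezernik~\cite{EJ} bounded the diameter of high rank classical groups with random generators by a power of $\log|G|$. Cassidy~\cite{Cas} proved that a bounded number of random permutations expand on $m$-tuples when $m$ is at most a small power of $n$. Expanding sets of size $O(\log\log|G|)$ also appear in the work of Meshulam and Wigderson~\cite{MW}, for certain semidirect products and generators adapted to them.

\subsection*{Notation:}
Logarithms are natural. The letters $c$ and $C$ denote positive absolute constants, which may change from line to line. We write $\tau$ for the trace divided by the dimension. For a self-adjoint operator $T$, the proportion of its eigenvalues which exceed $u$ is denoted by $N(T,u)$. We omit the superscript $\pi$ when it is clear, and we put $[n]=\{1,\dots,n\}$.

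\subsection*{Structure:}
Section~\ref{sec:strategy} describes the effect of one new generator on the spectrum and outlines the method. Section~\ref{sec:angles} contains two estimates for the angle between a subspace and a random translate. Theorem~\ref{th:main} is proved in Section~\ref{sec:main}, and Theorems~\ref{th:sym} and~\ref{th:lie} in Section~\ref{sec:applications}.

\section{Strategy for Bounding the Spectral Gap}
\label{sec:strategy}

A new generator can raise the eigenvalues of $S_i$ by as much as $1$. It raises the large eigenvalues by much less if it moves the span of their eigenvectors to an almost perpendicular subspace.

\begin{obs}
\label{ob:step}
Let $S$ and $X$ be self-adjoint operators on a finite dimensional Hilbert space, with $\|X\|\leq1$. Let $x\geq2$, and let $P$ be the spectral projection of $S$ for the interval $(u-x,\infty)$. Then
\[
N(S+X,\,u+3/x)\leq N(S,u)+N(PXP,\,1/x).
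\]
\end{obs}

\begin{proof}
Let $v$ be perpendicular to the eigenvectors of $S$ with eigenvalues above $u$, and to those of $PXP$ with eigenvalues above $1/x$. Put $v_1=Pv$ and $v_2=v-v_1$. Then
\begin{align*}
\la Sv,v\ra&\leq u\|v_1\|^2+(u-x)\|v_2\|^2,\\
\la Xv,v\ra&\leq \tfrac1x\|v_1\|^2+2\|v_1\|\,\|v_2\|+\|v_2\|^2
\leq\tfrac3x\|v_1\|^2+\left(1+\tfrac x2\right)\|v_2\|^2 .
\end{align*}
The sum is at most $(u+3/x)\|v\|^2$, and the minimax principle finishes the proof.
\end{proof}

We shall place barriers on the real line, at distance $x$ from each other, and move all of them by $3/x$ whenever a generator is added. Suppose that a proportion $\delta$ of the eigenvalues lies above one barrier. By Schur's lemma, only a proportion of about $\delta^2$ can then cross the next one. After $J\approx\log\log D$ barriers the proportion is below $1/D$, so it is zero. At the end the last barrier is about $Jx+3k/x$ above the starting point, and this is $O(\sqrt{kJ})$ for the best $x$.

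The repeated squaring is analogous to the layered induction of Azar, Broder, Karlin and Upfal~\cite{ABKU}. Moving barriers for eigenvalues were used by Batson, Spielman and Srivastava~\cite{BSS}.

\section{Angle between a subspace and a random translate}
\label{sec:angles}

\subsection{Arbitrary groups}

The singular values of $P\pi(g)P$ are the cosines of the principal angles between the range of $P$ and its translate. They control the last term in Observation~\ref{ob:step}.

\begin{lem}
\label{lem:schur}
Let $P$ be an orthogonal projection in the space of $\pi$, let $U=\pi(g)$, and let $X=\pm(U+U^{-1})/2$. For every integer $L\geq1$,
\[
N(PXP,1/x)\leq x^{2L}\,\tau\left((PUPU^{-1})^L\right).
\]
If $\pi$ is irreducible and $g$ is uniform, then $\E\,N(PXP,1/x)\leq x^2\tau(P)^2$.
\end{lem}

\begin{proof}
The left side is at most $x^{2L}\tau((PXP)^{2L})$, and the Schatten $2L$-norm of $PXP$ is at most that of $PUP$. This gives the first claim. For the second take $L=1$, and note that $\E\,UPU^{-1}$ is the scalar $\tau(P)$ by Schur's lemma.
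\end{proof}

\subsection{Permutations}

In the symmetric group one can take $L$ large. The next lemma is used only for Theorem~\ref{th:sym}. Let $f(w)$ denote the proportion of points fixed by $w\in\Sym(n)$.

\begin{lem}
\label{lem:perm}
Let $\mu$ be the convolution square of a symmetric probability measure on $\Sym(n)$. Let $L,\ell,m$ be positive integers with $8\ell\leq m$ and $\eta=120mL^4/n\leq10^{-4}$. Suppose that
\begin{itemize}
\item[a)] a $\mu$-random permutation sends any given $\ell$-tuple of distinct points to any given $\ell$-tuple with probability at most $\alpha$;
\item[b)] $\mu$ has norm at most $\beta$ on the orthogonal complement of the $\Sym(n)$-invariant functions on $[n]^m$.
\end{itemize}
Put $\kappa=2\sqrt{8^\ell\alpha\beta}$. Let $a_i,b_i$ have law $\mu$, let $g$ be uniform in $\Sym(n)$, and let all of them be independent. Then $W=a_1(gb_1g^{-1})\cdots a_L(gb_Lg^{-1})$ satisfies
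\[
\E\,f(W)^{2m}\leq e^{2\eta m}\beta\kappa^{2L-1}+8^Le^{-m}.
\]
\end{lem}

\begin{proof}
\emph{Step 1: two models.}
Regard $[n]$ as a set of edges joining two vertices, of types $A$ and $B$. Give the edge $y$ the label $y$ at its $A$-end and the label $g^{-1}y$ at its $B$-end. Then $a_i$ permutes the edges through their $A$-labels, and $gb_ig^{-1}$ permutes them by applying $b_i$ to their $B$-labels.

The same rule defines a permutation of the edges of a bipartite $n$-regular tree, once the edges at each vertex are labelled by $[n]$. Choose these labellings uniformly and independently, and place a particle on a root edge. The $2L$ factors of $W$ move the particle at times $1,\dots,2L$. For fixed $a_i,b_i$, let $f_*$ be the probability that it ends at the root.

Each move preserves the law of the labelled tree seen from the particle: it applies a fixed permutation to a uniform label, and the branches at that vertex are independent and identically distributed. In particular, at any given time each label of the occupied edge is uniform. We refer to this as stationarity.

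\smallskip
\emph{Step 2: comparison.}
We claim that for fixed $a_i,b_i$,
\begin{equation}
\label{eq:compare}
\E_g\,f(W)^{2m}\leq(f_*+\eta)^{2m}\leq e^{2\eta m}f_*^m+(4\eta)^m .
\end{equation}
The second inequality follows from the binomial theorem. The left side is the probability that $2m$ independent uniform points are all fixed. As in~\cite{BS}, follow their trajectories one after another, revealing values of $g$ only when needed. It suffices to show that each trajectory closes up with conditional probability at most $f_*+\eta$.

When a particle reaches a new edge, the label at its other end is uniform in the tree, and uniform among the unused labels in the two-vertex graph. Hence the two models can be coupled so that they agree unless one of the following happens in the tree:
\begin{itemize}
\item[(i)] the particle meets a label of some type already used by an earlier trajectory;
\item[(ii)] it visits two different edges with the same label of the same type.
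\end{itemize}
By stationarity, (i) has probability at most $4m(2L+1)^2/n\leq36mL^2/n$.

For (ii), fix the type and the two times. By stationarity we may count time from the first of them. Let $v$ be the endpoint of that type at the first time, and let $y$ be the label there. At the second time the particle must be strictly inside the branch beyond some edge $e$ at $v$. Let $j_1$ and $j_2$ be the first and the last time, up to then, at which it occupies $e$. The labelling of this branch is independent of everything revealed before the arrival at $e$, including $y$. After time $j_2$ the motion depends only on this labelling. A particle placed on $e$ at time $j_2$ has label $y$ at the second time with probability $1/n$, again by stationarity. So each pair $(j_1,j_2)$ contributes at most $1/n$. Summing over all choices bounds the probability of (ii) by $(2L+1)^4/n\leq81L^4/n$. This proves~\eqref{eq:compare}.

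\smallskip
\emph{Step 3: several particles.}
Take $m$ independently labelled trees. A configuration is a choice of one edge in each tree, and $o$ is the configuration of roots. On the $\ell^2$-space of configurations, let $M_A$ and $M_B$ be the operators by which $\mu$ acts through the $A$-labels and the $B$-labels. Let $\Pi_A$ and $\Pi_B$ be the corresponding operators for the uniform measure on $\Sym(n)$. Then
\[
\E f_*^m=\E\,\la(M_AM_B)^L\delta_o,\delta_o\ra .
\]
Each of the two actions is a direct sum of copies of the action on $[n]^m$. Thus $0\leq M_A-\Pi_A\leq\beta$, and the same holds for $B$.

Call a configuration regular if its $A$-labels take at least $3m/4$ distinct values, and so do its $B$-labels. Let $R$ be the projection onto the span of the regular configurations, and put
\[
T_A=R(M_A-\Pi_A)R,\qquad T_B=R(M_B-\Pi_B)R .
\]
By stationarity, at any given time the configuration is irregular with probability at most $\zeta=2^{m+1}(m/n)^{m/4}$. So inserting $R$ around every factor changes $\E f_*^m$ by at most $(2L+1)\zeta$.

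Next replace the factors $M$ by $M-\Pi$ one at a time, bounding the absolute values of the entries of $M-\Pi$ by the entries of $M+\Pi$. The error is at most a sum of $4^L$ return probabilities. In each of them a specified step applies a uniform permutation to a regular configuration. Given all the other steps, a return prescribes the values of this permutation at $3m/4$ or more points. This has probability at most $(n-m)^{-3m/4}\leq\zeta$. Therefore
\begin{equation}
\label{eq:tree}
\E f_*^m\leq\E\,\|(T_AT_B)^L\|+(4^L+2L+1)\zeta .
\end{equation}

\smallskip
\emph{Step 4: the angle.}
We use a ping-pong argument in the style of~\cite{Pow}. The entrance of a vertex is the edge at this vertex nearest to the root. Every edge is the entrance of at least one of its ends. Let $H$ be the projection onto the span of the configurations in which at least $m/2$ edges are entrances of their $A$-ends.

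The norm of $HT_AH$ is at most that of $HRM_ARH$, hence at most the largest row sum of the latter matrix. Start from a regular configuration and select $\lceil3m/4\rceil$ particles with distinct $A$-labels. To reach the range of $H$, a permutation must send at least $m/4$ of them to prescribed labels. By a), this has probability at most
\[
\alpha\binom m\ell\Big/\binom{\lceil m/4\rceil}{\ell}\leq8^\ell\alpha .
\]
The same argument for $B$ gives $\|(1-H)T_B(1-H)\|\leq8^\ell\alpha$. Consequently
\[
\|T_A^{1/2}T_B^{1/2}\|\leq\|T_A^{1/2}H\|\,\|T_B^{1/2}\|+\|T_A^{1/2}\|\,\|(1-H)T_B^{1/2}\|\leq\kappa ,
\]
and $\|(T_AT_B)^L\|\leq\beta\kappa^{2L-1}$. Both $e^{2\eta m}\zeta$ and $(4\eta)^m$ are at most $e^{-m}$, so the lemma follows from~\eqref{eq:compare} and~\eqref{eq:tree}.
\end{proof}

\section{Main Result}
\label{sec:main}

\subsection{Proof of Theorem~\ref{th:main}}

We first prove a more flexible statement. It turns a bound for most eigenvalues into a bound for all of them.

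\begin{theorem}
\label{th:barriers}
Let $\RR$ be a set of irreducible representations of dimension at most $D$. Let $k\geq2$, $s\geq20\log k$ and $u\geq0$, let $b$ be a positive integer, and put
\[
J=\left\lceil\log_{3/2}\left(2+s^{-1}\log D\right)\right\rceil .
\]
Let $\mathcal E$ be the event that $N(\pm S_i^\pi,u)\leq e^{-s}$ for both signs, all $\pi\in\RR$ and all $i\leq k$. Then on $\mathcal E$, outside an event of probability at most $2|\RR|e^{-bs/4}$,
\[
\|S_i^\pi\|\leq u+4\sqrt{kJ}+b\qquad\mbox{for all $\pi\in\RR$ and $i\leq k$.}
\]
\end{theorem}

\begin{proof}
We may assume that $J\leq k$. Fix $\pi$. We bound the largest eigenvalue of $S_i$, and the same proof applies to $-S_i$. Put
\[
x=2\sqrt{k/J},\qquad \delta_j=\exp\left(-(3/2)^js\right),\qquad u_{i,j}=u+jx+3i/x+b_i ,
\]
where $b_i$ is the number of bad steps among the first $i$, defined recursively as follows. For $1\leq j\leq J$, let $P_j$ be the spectral projection of $S_i$ for $(u_{i,j-1},\infty)$. Step $i+1$ is bad if, for some $j$,
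\[
\tau(P_j)\leq\delta_{j-1}\qquad\mbox{and}\qquad N(P_jX_{i+1}P_j,1/x)>\delta_j/k .
\]
By Lemma~\ref{lem:schur} and Markov's inequality, the probability of this, given $g_1,\dots,g_i$, is at most
\[
\sum_{j=1}^J kx^2\delta_{j-1}^2/\delta_j\leq Jkx^2e^{-s/2}=4k^2e^{-s/2}.
\]
So the probability of $b$ or more bad steps is at most $(4k^3e^{-s/2})^b\leq e^{-bs/4}$.

On $\mathcal E$ we have $N(S_i,u_{i,0})\leq\delta_0$ for all $i$. We show by induction on $i$ that also
\[
N(S_i,u_{i,j})\leq(i/k)\,\delta_j\qquad(1\leq j\leq J).
\]
This is clear for $i=0$. At a bad step the eigenvalues rise by at most $1$, and the barriers rise by more. At any other step we have $\tau(P_j)\leq\delta_{j-1}$ for every $j$, and Observation~\ref{ob:step} shows that the left side increases by at most $\delta_j/k$.

Since $\delta_J<1/D$, no eigenvalue of $S_i$ exceeds $u_{i,J}\leq u+4\sqrt{kJ}+b_k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
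The event $\mathcal E$ is handled by the argument of Ahlswede and Winter~\cite{AW}. For $\pi\in\RR$ we have $\E X_i=0$, and $e^{\theta X_i}\leq\cosh\theta+X_i\sinh\theta$ for real $\theta$. The Golden--Thompson inequality and induction give $\E\,\tau(e^{\theta S_i})\leq e^{k\theta^2/2}$. Hence $\E\,N(\pm S_i,u)\leq e^{-u^2/2k}$. Take
\[
s=20\log k,\qquad u^2=2k\log(4k^{21}|\RR|/\eta),\qquad b=\lceil\log(4|\RR|/\eta)\rceil .
\]
Then $\mathcal E$ fails with probability at most $\eta/2$, and the exceptional event in Theorem~\ref{th:barriers} has probability at most $\eta/2$. Each of $u^2/k$, $J$ and $b$ is bounded by a constant times the logarithm in the statement. We may assume that this logarithm is at most $k$, since $\|S_i\|\leq k$. The result follows.
\end{proof}

\subsection{Sharpness}

The term $\log\log D$ cannot be removed. The reason is the amenability obstruction of Lubotzky and Weiss~\cite{LW}.

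\begin{example}
\label{ex:affine}
Let $G$ be the affine group of $\F_p$, and let $\pi$ be its irreducible representation on functions with sum zero. Take any maps $g_i(y)=a_iy+b_i$ and an integer $R\geq2$. Write $a^e=\prod a_i^{e_i}$, and let $\nu$ be the law of
\[
a^e\sum_{i=1}^k\ \sum_{d\in\{0,\dots,R\}^k}c_{i,d}\,b_i\,a^{-d},
\]
where all $e_i$ and $c_{i,d}$ are independent and uniform in $\{0,\dots,R-1\}$. Applying $g_i$ amounts to adding $1$ to $e_i$ and to one coefficient. So $g_i$ moves $\nu$ by at most $2/R$ in total variation, and $\la g_i\sqrt\nu,\sqrt\nu\ra\geq1-2/R$. The support of $\nu$ has at most $R^{k+k(R+1)^k}$ points. If this is at most $p/R$, then $\|S_k^\pi\|\geq(1-3/R)k$. Thus no set of $o(\log\log p)$ elements has a uniform spectral gap in $\pi$.
\end{example}

\section{Applications}
\label{sec:applications}

In each theorem it suffices to treat $k_0\leq k\leq2k_0$, where $k_0$ is the stated lower bound, rounded up. Indeed, a longer list can be cut into blocks of this size, and its $\lambda$ is at most the weighted average of the values for the blocks. If each block has $\lambda\leq\e$ with probability $1-o(1)$, then by Markov's inequality the average is at most $2\e$ with probability $1-o(1)$. We also assume that $\e<1/2$.

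\subsection{Symmetric and alternating groups}

The level of an irreducible character $\chi$ of $\Sym(n)$ is $n$ minus the larger of the lengths of the first row and the first column of its diagram. An irreducible representation of $\Alt(n)$ is the restriction of one of $\Sym(n)$, or one of two constituents of equal dimension of such a restriction. We give it the same level.

There are $e^{O(\sqrt d)}$ representations of level at most $d$, and their dimensions are at most $n^d$. The constituents of the action on $[n]^d$ have level at most $d$. Roichman's theorem~\cite{Roi} gives constants $c>0$ and $q_0<1$ such that a character of level $d$ satisfies
\[
|\chi(w)|/\chi(1)\leq\max(1-d/n,\,q_0)^{cn(1-f(w))}.
\]
Hence, for an absolute constant $0<c_0\leq1$, this ratio is at most $e^{-c_0d(1-f(w))}$. Since $e^{-2\sigma}\leq1-\sigma$ for $0\leq\sigma\leq1/2$, we obtain
\begin{equation}
\label{eq:roichman}
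|\chi(w)|/\chi(1)\leq f(w)^{2m}+e^{-2m}\qquad\mbox{whenever } m\leq c_0d/4 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:sym}]
We divide the representations into $O(\log\log n)$ stages, each with $O(\log\log n)$ barriers. Lemma~\ref{lem:perm} will control the lowest barrier of a stage, and Schur's lemma the others.

\smallskip
\emph{Stages and barriers.}
Put $\Lambda=\log\log n$, $A=\lceil5\Lambda\rceil$, $h=\lceil6\Lambda\rceil$ and $x=24/\e$. Define
\[
m_0=\Lambda^3,\qquad m_a=(n/\log n)^{1/5}\,m_{a-1}^{4/5}\quad(1\leq a\leq A).
\]
Then $m_A\geq n/(2\log n)$ for large $n$. The size $p$ of a nontrivial irreducible representation $\pi$ is the minimum of its level and $m_A$. Note that $\log\dim\pi\leq2p\log^2n$. We put $\pi$ in stage $0$ if $p\leq m_0$, and in stage $a\geq1$ if $m_{a-1}<p\leq m_a$. For $p>m_0$, the number of representations of size $p$ is $e^{o(p/\Lambda)}$, uniformly in $p$.

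The barriers are
\[
u_{i,a,j}=\e k/2+3i/x+(10ha+j)x\qquad(-1\leq j\leq h).
\]
They are all at most $\e k$ if the constant in the theorem is large enough.

Let $c_2>0$ be a small constant depending on $\e$. For $\pi$ of size $p$, put $s=c_2p/\Lambda$ and $\delta_j=\exp(-(3/2)^js)$. Call time $i$ good if $\|S_i^\pi\|\leq\e k/2$ for all $\pi$ in stage $0$, and
\begin{equation}
\label{eq:invariant}
N(\pm S_i^\pi,u_{i,a,j})\leq(i/k)\,\delta_j\qquad(0\leq j\leq h)
\end{equation}
for every $a\geq1$ and every $\pi$ in stage $a$. Since $(3/2)^h\geq(\log n)^{2.4}$, we have $\delta_h<1/\dim\pi$. So at a good time
\begin{equation}
\label{eq:norms}
\|S_i^\pi\|\leq u_{i,a,h}\qquad\mbox{for all $\pi$ in stages $0,\dots,a$.}
\end{equation}
It therefore suffices to show that time $k$ is good with probability $1-o(1)$.

Time $0$ is good. Apply Theorem~\ref{th:main} to stage $0$, with failure probability $1/\log n$. The logarithm in that theorem is $O(\Lambda^{3/2})=o(k)$, so the condition on stage $0$ holds at all times with probability $1-o(1)$.

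Now condition on $g_1,\dots,g_i$ and suppose that time $i$ is good. Fix a sign and a representation $\pi$ of size $p$ in stage $a\geq1$. For each $j\geq1$, the argument of Theorem~\ref{th:barriers} shows that~\eqref{eq:invariant} fails at time $i+1$ with probability at most $kx^2e^{-s/2}$.

\smallskip
\emph{The lowest barrier.}
Put $v=u_{i,a,-1}$, $\rho=v/k$ and $\theta=hx/v$. Then $\e/2\leq\rho\leq\e$, and $\theta$ is of order $1/\Lambda$. Let $P$ be the spectral projection of $\pm S_i^\pi$ for $(v,\infty)$. We shall prove that
\begin{equation}
\label{eq:lowest}
\E\,N(\pm PX_{i+1}P,1/x)\leq e^{-2s}.
\end{equation}

Let $c_1>0$ be a small constant depending on $\e$, and set
\[
m=\lfloor c_0p/4\rfloor,\qquad t=2\lfloor c_1m_{a-1}\rfloor,\qquad L=\lceil p/m_{a-1}\rceil,\qquad \ell=\lfloor\theta t/5\rfloor .
\]
Then $c_1p\leq tL\leq4c_1p$ and $L=o(p/\Lambda)$. Also $\ell\to\infty$, and $\ell\leq\min(m/8,m_{a-1})$ for large $n$. The definition of $m_a$ gives $\eta=120mL^4/n=O(1/\log n)$.

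Consider the probability measure on $G$ which puts mass $1/2k$ on each of $g_1^{\pm1},\dots,g_i^{\pm1}$ and spreads the remaining mass uniformly. Let $\mu$ be its $t$-th convolution power. It acts as $(S_i/k)^t$ in every nontrivial irreducible representation.

We have $u_{i,a-1,h}\leq v(1-8\theta)$ and $u_{i,a,h}\leq v(1+2\theta)$. Apply~\eqref{eq:norms} to the actions on $\ell$-tuples and on $m$-tuples. It shows that the hypotheses of Lemma~\ref{lem:perm} hold with
\[
\alpha=2\rho^te^{-8\theta t},\qquad \beta=\rho^te^{2\theta t}.
\]
Here the constant functions contribute at most $(n-\ell)^{-\ell}$ to $\alpha$. This is absorbed by the factor $2$, because $(\ell/t)\log n\to\infty$. Since $8^{\ell+1}\leq e^{\theta t}$, we get $\kappa\leq\rho^te^{-5\theta t/2}$, and so
\[
\beta\kappa^{2L-1}\leq\rho^{2tL}e^{-\theta tL/2}.
\]

As $t$ is even, $P\leq\rho^{-t}\pi(\mu)$. For positive semidefinite $Y$ and $Z$, the quantity $\tau((YZ)^L)$ is nonnegative and increasing in each of them. Hence, with $U=\pi(g_{i+1})$,
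\[
\tau\left((PUPU^{-1})^L\right)\leq\rho^{-2tL}\,\tau\left((\pi(\mu)U\pi(\mu)U^{-1})^L\right).
\]
The expectation of the last trace is $\E\,\tau(\pi(W))$, with $W$ as in Lemma~\ref{lem:perm}. We bound it by~\eqref{eq:roichman} and that lemma. For $\Alt(n)$ we lose a factor $2$ by adding the other constituent, whose trace is nonnegative, and another factor $2$ by conditioning $g$ to be even. Lemma~\ref{lem:schur} now gives
\[
\E\,N(\pm PX_{i+1}P,1/x)\leq4x^{2L}\left(e^{2\eta m-\theta tL/2}+(2/\e)^{2tL}\,9^Le^{-m}\right).
\]
Choose $c_1$ so that $(2/\e)^{2tL}\leq e^{m/2}$. Both $L$ and $\eta m$ are $o(p/\Lambda)$, whereas $\theta tL$ is of order $c_1p/\Lambda$. This proves~\eqref{eq:lowest} for a suitable $c_2$.

By~\eqref{eq:lowest}, Markov's inequality and Observation~\ref{ob:step}, the bound~\eqref{eq:invariant} for $j=0$ fails at time $i+1$ with probability at most $ke^{-s}$. Summing over times, signs, barriers and representations, the total probability of failure is at most
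\[
o(1)+\sum_{p>\Lambda^3}\Lambda^{O(1)}\,e^{o(p/\Lambda)}\,e^{-c_2p/(2\Lambda)}=o(1).\qedhere
\]
\end{proof}

\subsection{Groups of Lie type}

Let $G$ be a finite simple group of Lie type of rank $r$ over $\F_q$, and put $Q=q^r$. We may assume that $Q$ is large. We use the following results.
\begin{itemize}
\item $G$ has at most $Q^C$ irreducible characters~\cite{FG}, and the nontrivial ones have degree at least $Q^c$~\cite{LS}.
\item By Larsen and Tiep~\cite{LT}, every irreducible character satisfies
\[
|\chi(g)|\leq\chi(1)^{1-c\log|g^G|/\log|G|}.
\]
For a classical group in dimension $n$, the equivalent form of this theorem is $|\chi(g)|\leq\chi(1)^{1-c\nu(g)/n}$. Here $\nu(g)$ is the codimension of the largest eigenspace of a lift of $g$, over the algebraic closure.
\end{itemize}
A nontrivial conjugacy class has at least $Q^c$ elements, because $G$ permutes it nontrivially. Thus, for nontrivial $\chi$,
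\begin{equation}
\label{eq:gluck}
|\chi(g)|/\chi(1)\leq q^{-c}\qquad(g\neq1).
\end{equation}

If $r\leq100$, let $\Omega$ be the set of cosets of a Borel subgroup. Otherwise $G$ is classical, and we let $\Omega$ be the set of singular one-dimensional subspaces of the natural module. (In the linear case all subspaces count as totally singular. Odd dimensional orthogonal groups in characteristic $2$ are regarded as symplectic.) The action on $\Omega$ is transitive, $Q^c\leq|\Omega|\leq Q^C$, and $G$ has boundedly many orbits on $\Omega^2$. So the set $\RR_0$ of nontrivial constituents of $\C^\Omega$ has bounded size.

Let $\mathrm{fix}(g)$ be the number of fixed points of $g$ in $\Omega$. For all $g$ and all nontrivial $\chi$,
\begin{equation}
\label{eq:dichotomy}
|\chi(g)|/\chi(1)\leq Q^{-c}\left(1+\mathrm{fix}(g)\right).
\end{equation}
For $r\leq100$ this follows from~\eqref{eq:gluck}. For $r>100$ it follows from the bound of Larsen and Tiep when $\nu(g)\geq n/10$. If $\nu(g)<n/10$, the largest eigenspace is defined over the ground field. It meets a maximal totally singular subspace in dimension at least $2n/5-1$, so $\mathrm{fix}(g)\geq Q^c$.

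\begin{lem}
\label{lem:lie}
There are absolute constants $\gamma,c_3>0$ with the following property. Let $2\leq k\leq Q^{c_3}$ and $1/k\leq\rho\leq1/2$. Suppose that, with probability $1-o(1)$, we have $\|S_i^\sigma\|\leq\rho k$ for all $\sigma\in\RR_0$ and $i\leq k$. Then, with probability $1-o(1)$,
\[
\lambda\leq\rho^\gamma+C\sqrt{\log(2r)/k}.
\]
\end{lem}

\begin{proof}
Let $t$ be the least even integer with $|\Omega|\rho^t\leq1$, so that $\rho^t\geq Q^{-C}$. The operator $(S_i/k)^t$ comes from a nonnegative measure of mass at most $1$ on $G$. On the event in the hypothesis, its trace on $\C^\Omega$ is at most $2$. By~\eqref{eq:dichotomy}, $\tau((S_i^\pi/k)^t)\leq3Q^{-c}$ for every nontrivial irreducible $\pi$. For small $\gamma$ it follows that
\[
N(\pm S_i^\pi,\rho^\gamma k)\leq3Q^{-c}\rho^{-\gamma t}\leq Q^{-c/2}.
\]
Apply Theorem~\ref{th:barriers} to all nontrivial irreducible representations, with $s=\frac c2\log Q$ and with $b$ a large constant. Here $J=O(\log2r)$, because $\log|G|=O(r\log Q)$.
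\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:lie}]
a) Apply Theorem~\ref{th:main} to $\RR_0$, with $\eta=1/\log|G|$. It gives the hypothesis of Lemma~\ref{lem:lie} with $\rho=O(C(\e)^{-1/2})$. The conclusion is $\lambda\leq\e$ if $C(\e)$ is large.

b) If $\log q\leq n^4$, then $\log\log|G|=O(\log n)$ and part a) applies. Suppose that $\log q>n^4$, so that $q\to\infty$. We first show that the generators have no short relation. This is the argument of~\cite{GHSSV}, with the dependence on $n$ made explicit.

The group $G$ is the quotient by scalars of a subgroup of index at most $2$ in $\mathbf G(\F_q)$, for a connected classical group $\mathbf G$. The variety $\mathbf G$ is a component of a variety defined by equations of degree at most $n$ in at most $2n^2$ variables. Inversion is given by polynomials of degree at most $n$. Let $w$ be a nontrivial reduced word of length at most $\log q$. By Borel's theorem~\cite{Bor}, the word map of $w$ is dominant, so $w$ takes scalar values only on a proper subvariety of $\mathbf G^k$. By B\'ezout's inequality, its components have total degree at most $(n\log q)^{2kn^2}$. A variety of dimension $d$ and total degree $\Delta$ has at most $\Delta q^d$ rational points, and $|\mathbf G(\F_q)|\geq(q/2)^{\dim\mathbf G}$. Hence $w(g_1,\dots,g_k)=1$ with probability at most
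\[
(4n\log q)^{2kn^2}/q\leq q^{-1/2},
\]
because $kn^2\log\log q=o(\log q)$.

Put $t=2\lfloor\log q/(8\log2k)\rfloor$. There are at most $2q^{1/4}$ words of length at most $t$. So with probability $1-o(1)$ no nontrivial reduced word of length at most $t$ is a relation. At most $2^t(2k)^{t/2}$ words of length $t$ reduce to the empty word. By~\eqref{eq:gluck}, for every nontrivial irreducible $\pi$,
\[
\tau\left((S_i^\pi/k)^t\right)\leq(2/k)^{t/2}+q^{-c}\leq q^{-c'},
\]
where $c'>0$ is absolute and we assume that $k\geq8$. Since $k^t\leq q^{1/4}$, this gives $N(\pm S_i^\pi,k^{1-c'})\leq q^{-c'/2}$.

Apply Theorem~\ref{th:barriers} to $\RR_0$, with $s=\frac{c'}2\log q$ and $b=1$. Now $J=O(\log n)$, so the hypothesis of Lemma~\ref{lem:lie} holds with $\rho=k^{-c'}+C\sqrt{\log n/k}$. For large $C(\e)$ the lemma gives $\lambda\leq\e$.
\end{proof}

\begin{remark}
Together with~\cite{BGGT} for the exceptional groups, Theorem~\ref{th:lie} shows that $O(\log2r)$ random elements of any simple group of Lie type of rank $r$ have an absolute spectral gap. Example~\ref{ex:affine} shows that Schur's lemma alone cannot reduce this to a bounded number.
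\end{remark}

\begin{thebibliography}{99}

\bibitem{AW} R.~Ahlswede and A.~Winter, \emph{Strong converse for identification via quantum channels}, IEEE Trans. Inform. Theory 48 (2002).

\bibitem{AR} N.~Alon and Y.~Roichman, \emph{Random Cayley graphs and expanders}, Random Structures Algorithms 5 (1994).

\bibitem{ABKU} Y.~Azar, A.~Broder, A.~Karlin and E.~Upfal, \emph{Balanced allocations}, SIAM J. Comput. 29 (1999).

\bibitem{BSS} J.~Batson, D.~Spielman and N.~Srivastava, \emph{Twice-Ramanujan sparsifiers}, SIAM J. Comput. 41 (2012).

\bibitem{Bor} A.~Borel, \emph{On free subgroups of semi-simple groups}, Enseign. Math. 29 (1983).

\bibitem{BG} J.~Bourgain and A.~Gamburd, \emph{Uniform expansion bounds for Cayley graphs of $\SL_2(\F_p)$}, Ann. of Math. 167 (2008).

\bibitem{BvH} T.~Brailovskaya and R.~van Handel, \emph{Universality and sharp matrix concentration inequalities}, Geom. Funct. Anal. 34 (2024).

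\bibitem{BGGT} E.~Breuillard, B.~Green, R.~Guralnick and T.~Tao, \emph{Expansion in finite simple groups of Lie type}, J. Eur. Math. Soc. 17 (2015).

\bibitem{BS} A.~Broder and E.~Shamir, \emph{On the second eigenvalue of random regular graphs}, Proc. 28th FOCS (1987).

\bibitem{Cas} E.~Cassidy, \emph{Random permutations acting on $k$-tuples have near-optimal spectral gap for $k=\mathrm{poly}(n)$}, preprint (2024).

\bibitem{EJ} S.~Eberhard and U.~Jezernik, \emph{Babai's conjecture for high-rank classical groups with random generators}, Invent. Math. 227 (2022).

\bibitem{FG} J.~Fulman and R.~Guralnick, \emph{Bounds on the number and sizes of conjugacy classes in finite Chevalley groups with applications to derangements}, Trans. Amer. Math. Soc. 364 (2012).

\bibitem{GHSSV} A.~Gamburd, S.~Hoory, M.~Shahshahani, A.~Shalev and B.~Vir\'ag, \emph{On the girth of random Cayley graphs}, Random Structures Algorithms 35 (2009).

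\bibitem{HSZ} H.~Helfgott, \'A.~Seress and A.~Zuk, \emph{Random generators of the symmetric group: diameter, mixing time and spectral gap}, J. Algebra 421 (2015).

\bibitem{KasSym} M.~Kassabov, \emph{Symmetric groups and expander graphs}, Invent. Math. 170 (2007).

\bibitem{Kas} M.~Kassabov, \emph{Subspace arrangements and property T}, Groups Geom. Dyn. 5 (2011).

\bibitem{KLN} M.~Kassabov, A.~Lubotzky and N.~Nikolov, \emph{Finite simple groups as expanders}, Proc. Natl. Acad. Sci. USA 103 (2006).

\bibitem{LR} Z.~Landau and A.~Russell, \emph{Random Cayley graphs are expanders: a simple proof of the Alon--Roichman theorem}, Electron. J. Combin. 11 (2004).

\bibitem{LS} V.~Landazuri and G.~Seitz, \emph{On the minimal degrees of projective representations of the finite Chevalley groups}, J. Algebra 32 (1974).

\bibitem{LT} M.~Larsen and P.~H.~Tiep, \emph{Uniform character bounds for finite classical groups}, Ann. of Math. 200 (2024).

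\bibitem{Lub} A.~Lubotzky, \emph{Expander graphs in pure and applied mathematics}, Bull. Amer. Math. Soc. 49 (2012).

\bibitem{LW} A.~Lubotzky and B.~Weiss, \emph{Groups and expanders}, in: Expanding graphs, DIMACS Series 10, Amer. Math. Soc., 1993.

\bibitem{MW} R.~Meshulam and A.~Wigderson, \emph{Expanders in group algebras}, Combinatorica 24 (2004).

\bibitem{Pow} R.~Powers, \emph{Simplicity of the $C^*$-algebra associated with the free group on two generators}, Duke Math. J. 42 (1975).

\bibitem{Roi} Y.~Roichman, \emph{Upper bound on the characters of the symmetric groups}, Invent. Math. 125 (1996).

\end{thebibliography}

\end{document}
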